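# Functorial transfer from $G_2$ to $\mathrm{GL}_7$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every cuspidal automorphic representation of a group of type $G_2$ over a number field transfers to $\mathrm{GL}_7$. No genericity or local hypothesis is needed. For every quaternionic cuspidal eigenform of level one, we deduce the functional equation and entireness of the standard $L$-function and the existence of Galois representations. We also deduce the Ramanujan conjecture for these forms, outside one explicit family of lifts.

## 1. Introduction

Let $r:G_2(\mathbb C)\to\mathrm{GL}_7(\mathbb C)$ be the standard representation. For a unitary cuspidal representation $\mu$ of $\mathrm{GL}_n$ put
$$\mu[d]=\mu|\cdot|^{(d-1)/2}\boxplus\mu|\cdot|^{(d-3)/2}\boxplus\cdots\boxplus\mu|\cdot|^{(1-d)/2}.$$
An isobaric sum of such representations is of *Arthur type*.

**Theorem A.** *Let $F$ be a number field, and let $\pi$ lie in the discrete automorphic spectrum of any form of $G_2$ over $F$. There is a unique isobaric automorphic representation $\Pi_7$ of $\mathrm{GL}_7(\mathbb A_F)$ such that:*

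1. *at every finite place where $\pi_v$ is unramified, $\Pi_{7,v}$ is unramified with Satake parameter $r(c(\pi_v))$;*
2. *at every archimedean place, the infinitesimal characters correspond under $r$.*

*Moreover, $1\boxplus\Pi_7$ is of Arthur type.*

Hence $L(s,\pi\times\tau)$ has a meromorphic continuation and functional equation for every cuspidal $\tau$ on every $\mathrm{GL}_n$, with the remaining local factors defined by $\Pi_7$.

**Corollary B.** *Suppose that $F$ is totally real and that $\pi_\infty$ has the infinitesimal character of a finite-dimensional representation. For every prime $p$ and isomorphism $\overline{\mathbb Q}_p\cong\mathbb C$, there is a continuous representation $\mathrm{Gal}(\overline F/F)\to\mathrm{GL}_7(\overline{\mathbb Q}_p)$ whose semisimple Frobenius class is $r(c(\pi_v))$ at each $v\nmid p$ where $\pi_v$ is unramified. If one unramified $\pi_v$ is tempered, then all are.*

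**Corollary C.** *Let $\pi$ be generated by a cuspidal quaternionic eigenform on $G_2$ of level one and weight $\ell\ge2$. Put*
$$\Lambda(s,\pi)=\Gamma_{\mathbb C}(s+\ell-1)\Gamma_{\mathbb C}(s+\ell)\Gamma_{\mathbb C}(s+2\ell-1)\Gamma_{\mathbb R}(s+1)\,L(s,\pi,r).$$

1. *$\Lambda(s,\pi)$ is entire, and $\Lambda(s,\pi)=\Lambda(1-s,\pi)$.*
2. *Either every $\pi_p$ is tempered, or $\Pi_7=\mu[2]\boxplus\mathrm{Sym}^2\mu$, where $\mu$ comes from an eigenform in $S_{2\ell}(\mathrm{SL}_2(\mathbb Z))$.*

### Earlier results

Çiçek, Davidoff, Dijols, Hammonds, Pollack and Roy [C+] proved the functional equation in Corollary C for even $\ell$, assuming that the Fourier coefficient of the cubic ring $\mathbb Z^3$ is nonzero. Gurevich and Segal continued the partial standard $L$-function in general, and Segal studied its poles [Se].

The weak transfer to $\mathrm{GL}_7$ was known when $\pi$ has a nonzero theta lift to $\mathrm{PGSp}_6$. This includes globally generic $\pi$, by Ginzburg, Rallis and Soudry [GRS1].

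Recent work uses the trace formula of $\mathrm{PGSO}_8$ twisted by triality. Gan [G] constructs the adjoint lift from $\mathrm{GL}_3$ to $\mathrm{GL}_8$. Du, Peng and Wang [DPW] give a coarse classification for $G_2$ in terms of parameters of $\mathrm{PGSO}_8$. Takanashi [T] proves the local character identities, and multiplicity formulas for generic parameters from $\mathrm{PGL}_3$ and $\mathrm{SO}_4$. An endoscopic classification by Gan, Shin and Takanashi is announced as work in progress in [G, T].

### What is new

Triality gives a representation $\Pi$ of $\mathrm{GL}_8$ with Satake parameters $1\oplus r(c(\pi_v))$. It does not show that $1$ is an isobaric summand of $\Pi$. Indeed, adjoint lifts from $\mathrm{GL}_3$ have Satake parameters of exactly this shape, and they are usually cuspidal. We must show that such representations never come from $G_2$.

Suppose $\Pi$ is cuspidal. We move $\pi$ to $F_4$ by a theta lift, and then to a cusp form $\Xi$ on $E_6$ (§4). Independently, we find a cusp form $\sigma$ on $\mathrm{PGL}_2$ with
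$$L(\tfrac12,\sigma)=0,\qquad L(\tfrac12,\Pi\times\sigma)\neq0$$
(§5). The Eisenstein series on $E_8$ induced from $\Xi\otimes\sigma$ then has a double pole, which is impossible (§6).

We use Arthur's classification [A] and the stable twisted trace formula [MW2]. Their remaining hypotheses are established in the preprints [AGIKMS] and [HD], so our results depend on these preprints. We do not prove compatibility at ramified places or a multiplicity formula.

## 2. Families and trace formulas

Write $G$ for split $G_2$. A *family* is a collection of semisimple classes $c_v$ in a dual group, given for almost all $v$. Its base change to $K$ is $c_K$. A *solvable extension* means a tower of cyclic extensions.

An isobaric representation is determined by its family, and we identify the two. Its cuspidal summands are its *constituents*. The *exponent* of $z\in\mathbb C^\times$ at $v$ is $\log|z|/\log q_v$. Satake eigenvalues of unitary cuspidal representations of $\mathrm{GL}_n$ have exponents in $(-\frac12,\frac12)$.

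We freely use Rankin–Selberg theory and the following known transfers:

- solvable base change [AC];
- $\mathrm{GL}_2\times\mathrm{GL}_2\to\mathrm{GL}_4$, the first four symmetric powers of $\mathrm{GL}_2$, and $\wedge^2$ of $\mathrm{GL}_4$ (Ramakrishnan, Gelbart–Jacquet, Kim–Shahidi, Kim; see [R, K]);
- transfer to $\mathrm{GL}_N$ from quasi-split classical groups [A, M], which takes discrete representations to representations of Arthur type, and from split $\mathrm{GSpin}$ groups [CFK];
- pull-back along central morphisms, and extension to groups with the same derived group [LS].

Rankin–Selberg convergence for $\mu$ and $\wedge^2\mu$ gives the weak Ramanujan property:

**(WR)** If $\mu$ is unitary cuspidal of degree at most 4 and $\epsilon>0$, its exponents lie in $(-\epsilon,\epsilon)$ at a set of places of density one.

For a twisted space $\tilde H=H\rtimes\theta$ with $H$ semisimple, and a family $c$, the stabilization [MW2, X.8.1] gives
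$$I^{\tilde H}_c(f)=\sum_L\iota(L)\,S^L_c(f^L),\qquad\iota(L)>0.\tag{1}$$
Here $f$ is a test function at a large finite set of places, $L$ runs over the elliptic endoscopic groups, and $S^L_c$ collects the families in the stable discrete spectrum $S^L$ that map to $c$.

The left side is the twisted trace on the $c$-part $L^2_c(H)$ of the discrete spectrum, plus *Levi terms*. These are induced from discrete representations of proper Levi subgroups that are fixed by a regular twisted Weyl element. Their central characters therefore have finite order.

We use the following cases. Centralizers in simply connected groups are connected, so all these endoscopic groups are split and can be read from affine Dynkin diagrams. The principal one is listed first.

| Space | Dual endoscopic groups |
|---|---|
| $G$, or its cyclic base change | $G_2,\ \mathrm{SO}_4,\ \mathrm{SL}_3$ |
| $\mathrm{PGSO}_8$ with triality | $G_2,\ \mathrm{SO}_4,\ \mathrm{PGL}_3$ |
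| $\mathrm{PGSO}_8$ with an outer involution | $B_3,\ B_2A_1$ |
| $F_4$ | $F_4,\ B_4,\ A_3A_1,\ C_3A_1,\ A_2A_2$ |
| adjoint $E_6$ with its outer involution | $F_4,\ C_4,\ B_3A_1,\ A_3A_1,\ A_2A_2$ |

Three consequences of the general theory will be used.

**(T1)** In (1) we may also prescribe infinitesimal characters, and Satake parameters at given unramified places. The fundamental lemma holds for the whole spherical Hecke algebra in every residue characteristic [LMW]. The two propositions below respect this extra information.

**(T2)** A family in $S^L$ comes from the discrete spectrum of a group obtained from $L$ by repeatedly taking endoscopic groups and Levi subgroups. Suppose $\hat L\subset\mathrm{Spin}_n$ is the preimage of a product of special orthogonal groups. Pulling back to the corresponding classical groups then shows that the image of the family in $\mathrm{GL}_n$ is of Arthur type.

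**(T3)** If $L$ is principal and $S^L_c$ is the trace on a nonzero unitary representation, then $S^L_c(f^L)\ne0$ for some $f$. Indeed, the description of the image of transfer [MW2, I.4.11] shows that every function on $L$ supported near $1$ is a transfer. Take one of the form $g*g^*$.

Call a family for $G$ *degenerate* if it comes from the unitary discrete spectrum of a proper Levi subgroup, or from $S^{\mathrm{SO}_4}$ or $S^{\mathrm{PGL}_3}$. The known transfers give the conclusion of Theorem A for degenerate families and their cyclic base changes.

**Proposition 2.1.** *Let $c$ occur in the discrete spectrum of a form of $G$, and let $K/F$ be cyclic of prime degree. Then $L^2_{c_K}(G_K)\neq0$, or $c_K$ is degenerate, or $c_K$ is the base change of a degenerate family.*

*Proof.* Exclude the last two cases. For each $c'$ with $c'_K=c_K$, the ordinary formula (1) says that $S^G_{c'}$ is the trace on $L^2_{c'}(G)$. The formula for the given form of $G$ shows that $S^G_c\ne0$. Now apply (T3) to the base change formula. ∎

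Until §8, $F$ is totally complex, $H=\mathrm{PGSO}_8$, and $\theta$ is triality.

**Proposition 2.2** (compare [G, DPW]). *If $L^2_c(G)\ne0$, then $\Pi=1\oplus r(c)$ is of Arthur type. At least one of the following holds:*

1. *$r(c)$ is isobaric;*
2. *all constituents of $\Pi$ are unitary, and one is a cubic character;*
3. *$I^{\tilde H}_c\neq0$.*

*Proof.* We may assume that $c$ is not degenerate. A family contributing to $S_c^{\mathrm{SL}_3}$ comes from an automorphic representation $\tau$ of $\mathrm{GL}_3$ with $\mathrm{Ad}(\tau)=\Pi$ as families. If some such $\tau$ is noncuspidal, we are in case 1. If it has a self-twist, it is induced from a cyclic cubic field and we are in case 2. In both cases the explicit form of $\mathrm{Ad}(\tau)$ is of Arthur type.

Otherwise (1) becomes
$$I^{\tilde H}_c(f)=\operatorname{tr}\big(f^G\mid L^2_c(G)\big)+\sum_\tau m_\tau\prod_v\operatorname{tr}\tau_v(f_v^{\mathrm{SL}_3}),\qquad m_\tau\ge1,\tag{2}$$
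with $\tau$ cuspidal and taken up to twist. We use Whittaker-normalized transfer factors. Both constants $\iota$ equal 1 by [KS, §6.4], because $G_2$ and $\mathrm{PGL}_3$ have trivial centre and the data have no outer automorphisms [G, §3]. (The constant printed in [DPW] for $\mathrm{SL}_3$ is different.)

A non-discrete $\tau_v$ is induced from $\mathrm{GL}_2$. This Levi datum is shared by $\mathrm{SL}_3$ and $G$ [G, §3]. By parabolic descent, $\operatorname{tr}\tau_v(f_v^{\mathrm{SL}_3})$ is the trace of $f_v^G$ on an induced representation of $G(F_v)$.

By [MW2, I.4.11], we can prescribe $f_v^G$ arbitrarily. Independently, we can prescribe any finitely supported traces of $f_v^{\mathrm{SL}_3}$ on discrete packets. We take the latter to be nonnegative. We let $f_v^G$ act as a projection: onto the invariants of a small compact open subgroup if $v$ is finite, and onto a large finite set of $K$-types if $v$ is infinite. The second choice is possible on the finitely many irreducible representations with a given infinitesimal character.

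All terms on the right of (2) are then nonnegative, and any chosen term can be made positive. So $I^{\tilde H}_c\neq0$. Pull back to $\mathrm{SO}_8$ and apply [A]. ∎

## 3. The shape of a counterexample

Call $c$ a *counterexample* if $L^2_c(G)\neq0$ and $r(c)$ is not isobaric. Then $c$ belongs to a cuspidal $\pi$, and $1$ is not a constituent of $\Pi$. We have
$$c_v(\Pi)=\{1,1,x^{\pm1},y^{\pm1},z^{\pm1}\},\qquad xyz=1.\tag{3}$$
If this multiset contains $-1$, it is stable under multiplication by $-1$. This gives:

**(Q)** If $\eta^2=1$ and $c_v(\eta)\in c_v(\Pi)$ for almost all $v$, then $\Pi\otimes\eta=\Pi$.

**Lemma 3.1.** *For a counterexample, $L^2_c(H)\neq0$, and $\Pi$ is a sum of distinct orthogonal cuspidal representations of degree at least 3. Every solvable base change of $c$ is a counterexample.*

*Proof.* By (Q), no quadratic character is a constituent.

Let $\Pi^0$ be the sum of the unitary constituents. Every other constituent is a twist by $|\cdot|^t$ with $|t|\ge\frac12$. So both eigenvalues $1$ in (3) belong to $\Pi^0$, which is self-dual of even degree.

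- In degree 2, $\Pi^0=1\boxplus1$.
- In degree 4, $L^S(s,\Pi^0)^2=\zeta^S(s)^2L^S(s,\wedge^2\Pi^0)$. This has a pole at $1$, so $\Pi^0$ contains $1$.
- In degree 6, the parameter of $\mathrm{SO}_8$ contains $\eta[2]$ or $\eta[3]$ exactly once, with $\eta^2=1$. The first is symplectic, and the second contains $\eta$.

All three are impossible, so $\Pi=\Pi^0$.

If a character $\chi$ of finite order were a constituent, then
$$L^S(s,\pi\otimes\chi^{-1},r)=L^S(s,\Pi\otimes\chi^{-1})/L^S(s,\chi^{-1})$$
would have a pole at $1$. By Segal's theorem [Se], such a pole forces $\chi^2=1$. So there is no such constituent, and $I_c^{\tilde H}\neq0$.

The proper Levi classes stable under triality have types $\emptyset$, $A_1$, $A_2$ and $A_1^3$. A Levi term of one of the first three types gives a character of finite order in $\Pi$. In the last type the three factors are permuted cyclically. Then $\Pi$ contains $\mu\boxtimes(\mu^\vee\otimes\chi)$ with $\deg\mu=2$ and $\chi^2=1$, and so contains $\chi$.

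Thus there are no Levi terms and $L^2_c(H)\ne0$. By [A], the constituents are distinct and orthogonal. In particular none has degree one.

It follows that $\Pi_K$ does not contain $1$ when $K/F$ is cyclic of prime degree. Proposition 2.1 and induction give the last assertion. Finally, an orthogonal constituent of degree two is dihedral, and would split after a quadratic base change. ∎

**Lemma 3.2.** *For a counterexample, either $\Pi_K$ is cuspidal for every solvable $K/F$, or $\Pi=\mathrm{Ad}(\tau)$ with $\tau=\mathrm{Ad}(\sigma)$ cuspidal and $\sigma$ cuspidal on $\mathrm{GL}_2$.*

*Proof.* The possible degrees are $8$, $4+4$ and $3+5$.

Suppose $\Pi=\mu_1\boxplus\mu_2$ has type $4+4$. After base change, both central characters are trivial. Each $\wedge^2\mu_i$ is then a sum of two representations of degree three. At almost every place one $\mu_i$ has eigenvalue $1$, so the virtual family $E_i=2-2\mu_i+\wedge^2\mu_i$ vanishes there. Hence $L^S(s,E_1\times E_2)=1$. But on expansion the numerator contains $\zeta^S(s)^4$, no factor vanishes at $1$, and the denominator has no pole there. This excludes $4+4$.

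Cyclic base change splits a cuspidal representation into parts of equal degree. So a cuspidal $\Pi$ remains cuspidal.

Now let $\Pi=\Pi_3\boxplus\Pi_5$, and let $\Sigma\subset L^2_c(H)$ be irreducible. The degrees are odd, so by [A] each automorphic constituent of its pull-back to $\mathrm{SO}_8$ has multiplicity one and is $\mathrm O_8$-stable. Two irreducible automorphic subspaces of $H$ sharing such a constituent differ by a quadratic twist [HS, Chapter 4]. This twists the half-spin families. These both equal $\Pi$, which has no quadratic self-twist. Hence $\Sigma$ has multiplicity one and is stable under the outer involution.

The left side of (1) for that involution is therefore nonzero. By (T2), a contribution from $B_3$ would give $1\subset\Pi$. Since $\Pi_3$ and $\Pi_5$ are cuspidal, $c$ comes from a cuspidal representation of $(\mathrm{Sp}_4\times\mathrm{SL}_2)/\mu_2$.

Extend it to the similitude group and transfer to $\mathrm{GL}_4\times\mathrm{GL}_2$. We obtain unitary cuspidal $X$ and $\sigma$ with $\Pi_3=\mathrm{Ad}(\sigma)$. The half-spin representation gives $c(\Pi)=c(X)\otimes c(\sigma)$. The pole of
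$$L^S(s,\Pi\times\Pi_3)=L^S(s,X\times\sigma)\,L^S(s,X\times\mathrm{Sym}^3\sigma\otimes\omega_\sigma^{-1})$$
forces $X^\vee=\mathrm{Sym}^3\sigma\otimes\omega_\sigma^{-1}$. Therefore $\Pi=\mathrm{Ad}(\mathrm{Ad}(\sigma))$. ∎

We exclude the first case in §§4–6 and the second in §7.

## 4. A cusp form on $E_6$

Let $c$ be a counterexample with $\Pi$ cuspidal. Consider $G_2\times\mathrm{SO}_3\subset F_4\subset E_6^{sc}$, and put
$$C_v=\big(c_v,\operatorname{diag}(q_v,1,q_v^{-1})\big).$$
The image of $C$ in the 27-dimensional representation is
$$\mathcal R=\Pi[3]\boxplus|\cdot|^2\boxplus1\boxplus|\cdot|^{-2}.\tag{4}$$

Rounding exponents to the nearest integer recovers the cocharacter $\operatorname{diag}(t,1,t^{-1})$ from $C_v$. We call its weights *levels*. The roots of level zero form a system $D_4$. The other roots form six 8-dimensional representations of $D_4$. On each of them, $C_v$ has eigenvalues $q_v^kc_v(\Pi)$ with $k\in\{\pm1,\pm2\}$.

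**Proposition 4.1.** *$C$ is the family of a cuspidal representation $\Xi$ of split adjoint $E_6$.*

We first show that $C$ does not come from the smaller groups in the trace formula.

Let $\hat L$ have simple factors of types $A$ and $C$. Consider central extensions $\mathcal G\to\hat L$ by tori, with $\mathcal G_{der}$ simply connected. An irreducible representation of $\mathcal G$ is *basic* if its restriction to $\mathcal G_{der}$ is trivial or is the defining representation of one factor. A family in $\hat L$ is *standard* if, after a solvable base change, it lifts to a family in some $\mathcal G$ whose basic images are all isobaric.

Automorphic families of $L$ are standard whenever $L$ is quasi-split with solvable splitting field. To see this, pass to a $z$-extension and enlarge its centre to a torus. Then pull back to general linear, unitary and odd $\mathrm{GSpin}$ groups, and apply the known transfers.

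A homomorphism $\hat L'\to\hat L$ lifts to $\mathcal G'\to\mathcal G$, because central extensions of $\mathcal G'$ by tori split. It therefore preserves standard families if each defining representation restricts to a sum of basic representations, their duals, and exterior squares for $\mathrm{SL}_4$. This applies to Levi and endoscopic embeddings. So, by (T2), the families in $S^L$ are standard.

**Lemma 4.2.** *$C$ does not come from a standard family in a subgroup of maximal rank with all factors of type $A$. Nor does it come from a standard family in $\mathrm{PSp}_8\subset E_6$.*

*Proof.* We may make a solvable base change, since $\Pi$ stays cuspidal.

In the first case, decompose the basic images into cuspidal blocks. The roots within the blocks form a subsystem $\Psi$. Their values on $C_v$ have exponents in $(-1,1)$.

Suppose a block has degree at least five, and take five of its weights. Their levels differ by at most one. Neither $A_4$ nor $A_2A_1$ is a subsystem of $D_4$, so the levels divide these weights as $4+1$. The four roots joining the two parts lie in one 8-dimensional representation, with one weight from each opposite pair. By (3), one of them takes the value $q_v^{\pm1}$, a contradiction.

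So all blocks have degree at most four. By (WR), at some place all roots in $\Psi$ have level zero. Thus $\Psi$ embeds in $D_4$, and so in $A_3$ or $A_1^4$. The 27-dimensional representation then splits into twists of characters, block representations and their duals, products $2\otimes2$, and $\wedge^24$. These are isobaric of degree at most six, contradicting (4).

In the second case there are an isobaric $X$ of degree eight and a unitary character $\omega$ with $X^\vee=X\otimes\omega^{-1}$ and $\wedge^2X\otimes\omega^{-1}=1\boxplus\mathcal R$. The level cocharacter is determined by $C_v$, so it lies in the fixed subgroup $\mathrm{PSp}_8$. Level 2 occurs only once in (4), so the cocharacter is $(1,1,0,0)$. Up to a unitary scalar,
$$c_v(X)=q_va_v\oplus b_v\oplus q_v^{-1}a_v,\qquad a_v\in\mathrm{SL}_2,\quad b_v\in\mathrm{Sp}_4.$$
By (4), the exponents of $a_v$ lie in $(-\frac14,\frac14)$, and those of $b_v$ lie in $(-\frac12,\frac12)$.

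The constituents of $X$ with positive central exponent have total degree at most four. By (WR), those containing the two largest eigenvalues contain no others. Thus
$$X=\sigma|\cdot|\boxplus Y\boxplus\sigma^\vee\omega|\cdot|^{-1},$$
where $\sigma$ has degree two and all its exponents lie in $(-\frac12,\frac12)$. This decomposition agrees with the one by levels at almost every place. Level zero gives
$$1\boxplus1\boxplus\Pi=(\sigma\boxtimes\sigma^\vee)\boxplus(\wedge^2Y\otimes\omega^{-1}),$$
again contradicting cuspidality. ∎

**Lemma 4.3.** *Suppose $C$ comes from a family in $\mathrm{Spin}_{10}\subset E_6$, with image $X$ in $\mathrm{GL}_{10}$. Then $X$ is not of Arthur type. Nor is it $1\boxplus X_7\boxplus\chi\boxplus\chi^{-1}$, with $X_7$ of Arthur type and $\chi$ a quasi-character.*

*Proof.* We have $27=1+10+16$. The weight $\varpi$ of the first summand takes the value $1$, so it has level zero. The ten-dimensional summand consists of the weights $\varpi'$ for which $-\varpi-\varpi'$ is a weight. At each place there are two possibilities.

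- If $\varpi$ is fixed by $D_4$, then $c_v(X)=c_v(\Pi)\cup\{q_v^{\pm2}\}$.
- Otherwise $c_v(X)$ has two exponents zero, four in $(\frac12,\frac32)$, and four in $(-\frac32,-\frac12)$.

Let $X_0$ be $X$ or $1\boxplus X_7$, so that $X_0$ is of Arthur type. In the second possibility, $X_0$ has no exponent in $(0,\frac12]$ or $[\frac32,\infty)$. Its summands $\mu[d]$ therefore have $d\in\{1,3\}$. It then has at least as many exponents in $(-\frac12,\frac12)$ as in $(\frac12,\frac32)$. But these numbers are at most two and at least three.

So $X=\Pi\boxplus|\cdot|^2\boxplus|\cdot|^{-2}$, which has neither of the stated forms. ∎

*Proof of Proposition 4.1.*

**The lift to $F_4$.** Use the pair $G_2\times F_4\subset E_8$ and the automorphic minimal representation [GRS1, GRS2]. We recall why the theta lift of $\pi$ is nonzero.

Take the Fourier coefficient of the minimal representation along the centre of the Heisenberg radical. On $E_7$ it gives the theta series of the Weil representation of $\mathrm{Sp}_{56}$, for a dense space of Schwartz functions $\Phi$ [GRS2]. The group $G_2$ preserves a polarization with Lagrangian $F^7\oplus V_7^3$, where $V_7$ is its standard module and the action on $F^7$ is trivial. On $G_2$ these series are $\sum_x\Phi(g^{-1}x)$.

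A generic fibre of the invariants on $V_7^3$ is a closed free orbit. An archimedean cutoff in the invariants isolates one such fibre with a rational point. So these series include all compactly supported Poincaré series on $G_2$, and they cannot all be orthogonal to $\pi$.

The lift has an infinitesimal character [Li] and has family $C$ [SW, Theorem 1.1]. Under the embedding in $E_6$,
$$C_3A_1\subset A_5A_1,\qquad A_2A_2\subset A_2^3,\qquad A_3A_1\subset B_4\subset\mathrm{Spin}_{10}.$$
Every proper dual Levi subgroup of $F_4$ lies in $C_3A_1$ or $A_2A_2$, except the one of type $B_3$. A discrete representation of that Levi gives the second form in Lemma 4.3.

The two lemmas and (T2) thus exclude all proper Levi subgroups and proper endoscopic groups. So the lift is cuspidal, and $S^{F_4}_C$ is the trace on a nonzero unitary representation.

**The transfer to $E_6$.** Among the twisted endoscopic groups, $A_3A_1$ lies in $A_5A_1$ through $\wedge^2$, and $A_2A_2$ lies in $A_2^3$. Lemma 4.2 excludes these and $C_4$. Lemma 4.3 excludes $B_3A_1\subset\mathrm{Spin}_{10}$. By (T3), $I_C^{\tilde E_6}\ne0$.

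It remains to exclude Levi terms and residual representations. Levi subgroups of type $A$ are excluded by Lemma 4.2.

The parabolic of type $D_5$ is not self-associate, so it supports no residual spectrum [MW1, IV.3.11]. In a Levi term, the twisted Weyl element inverts the one-dimensional centre. The central character is therefore quadratic. It is the character in $27=1+10+16$. By (Q) and the cuspidality of all $\Pi_K$, it is trivial. Now Lemma 4.3 applies.

For type $D_4$, all pieces of $27=8+8+8+1+1+1$ are isobaric by [CFK]. They must be the six constituents of (4). The central character is then not unitary, so there is no Levi term.

A cuspidal support of this type is a twist of a representation of $\mathrm{PGSO}_8$ whose three transfers equal $\Pi$. A pole at $s>0$ of one of its rank-one intertwining operators would give a residual representation of $\mathrm{PGSO}_{10}$ with parameter $\Pi\boxplus|\cdot|^s\boxplus|\cdot|^{-s}$. This is not an Arthur parameter for $\mathrm{SO}_{10}$. So all the intertwining operators are holomorphic on the closed positive chamber, and Langlands' contour shift produces no residual spectrum. ∎

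## 5. A nonvanishing theorem for $\mathrm{GL}_8\times\mathrm{GL}_2$

This section is independent of $G_2$.

**Theorem 5.1.** *Let $F$ be totally complex. Let $\Pi$ be an orthogonal cuspidal representation of $\mathrm{GL}_8(\mathbb A_F)$ with trivial central character. Suppose its local parameter contains $1$ at all archimedean and almost all finite places. Fix a finite set $T$ of finite places and, for each $v\mid\infty$, a finite set $\mathcal E_v$ of irreducible representations of $\mathrm{PGL}_2(F_v)$.*

*Then there is a cuspidal $\sigma$ on $\mathrm{PGL}_2$, supercuspidal at $T$ and with $\sigma_v\notin\mathcal E_v$ for $v\mid\infty$, such that*
$$\epsilon(\tfrac12,\sigma)=-1,\qquad L(\tfrac12,\Pi\times\sigma)\neq0.$$

Enlarge $T$ to contain the places above 2 and all finite places where $\Pi_v$ is ramified or lacks the eigenvalue $1$. Put $S=T\cup\{v\mid\infty\}$.

Let $V$ be split with hyperbolic basis $x_i,y_i$ $(1\le i\le4)$, and identify $\mathfrak{so}(V)=\wedge^2V$. For $i=1,2$, let $P_i\subset\mathrm O(V)$ stabilize $Fx_i$, and let $U_i$ be its unipotent radical. A vector $a$ defines the character $\exp(x\wedge z)\mapsto\psi(\langle a,z\rangle)$ on a group of elements $\exp(x\wedge z)$ with $x$ fixed.

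We use two Bessel models. Put $V'=\langle x_1,y_1,x_4,y_4\rangle$.

- $B_5(e)$ uses $U_1$ with an anisotropic character vector $e$. Its reductive part is $\mathrm O_5$.
- $B_3(w)$ uses $U_2\exp(x_3\wedge V')$ with character vectors $x_3$ and $w$, where $w\in V'$ is anisotropic. Its reductive part is $\mathrm O(V'\cap w^\perp)=\mathrm{PGL}_2\times\{\pm1\}$.

For $d\in F^\times$ put $e_d=x_4+dy_4$ and $w_d=x_4-dy_4$.

### Step 1. A cusp form on $\mathrm O(V)$ that forces the sign

For $v\in T$ choose a highly ramified dihedral supercuspidal $\sigma_v^0$. Stability of root numbers gives $\epsilon(\frac12,\Pi_v\times\sigma_v^0)=1$. Choose signs $\varepsilon_v$ with
$$\prod_{v\in T}\varepsilon_v\,\epsilon(\tfrac12,\sigma^0_v)=-1.\tag{5}$$
By the local Gross–Prasad theorem [MW3], some member $\Sigma_v$ of the $\mathrm O(V)$-packet of $\Pi_v$ has a $B_3(w_1)$-model for $\sigma_v^0$. Twisting by $\det$ if necessary, it has one for $\sigma_v^0\otimes\varepsilon_v$.

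For finite $v\notin T$ take $\Sigma_v$ spherical. Its parameter contains $1$, so it is a theta lift from $\mathrm{Sp}_6$. At a complex place, take the extension of the irreducible principal series that is a theta lift from $\mathrm{Sp}_6$ [AB].

Fix a finite place $v_1\notin T$, and a generic supercuspidal $\rho_1$ of $\mathrm{SO}_5(F_{v_1})$ with irreducible parameter. The unramified $\mathrm{SO}_8$-packet is one orbit under similitudes. By [MW3], after replacing $\Sigma_{v_1}$ by a similitude conjugate, it has a $B_5(e_1)$-model for $\rho_1$. It is still a theta lift.

Since $\Pi$ is cuspidal, its global component group for $\mathrm O_8$ is just the centre. The multiplicity formula [AG] therefore shows that $\Sigma=\bigotimes\Sigma_v$ is cuspidal automorphic, whatever determinant twists were chosen.

Suppose $\Sigma$ has a nonzero $B_3$-period against a cuspidal representation $\sigma\otimes(\varepsilon_v)_v$ with the prescribed components at $T$. Then $L(\frac12,\Pi\times\sigma)\neq0$ by [JZ, Theorem 5.7].

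For $v\notin T$, we use the transfer of generalized Whittaker models under theta lifting [GZ]. The orbit $(5,1^3)$ descends to $(4,1^2)$, so $\sigma_v\otimes\varepsilon_v$ occurs in the theta correspondence with $\mathrm{Mp}_2$. By Waldspurger's theorem (see [GS]), this means $\varepsilon_v=\epsilon(\frac12,\sigma_v)$. Automorphy gives $\prod_v\varepsilon_v=1$. With (5), we obtain $\epsilon(\frac12,\sigma)=-1$.

It remains to produce such a period with $\sigma_v\notin\mathcal E_v$.

### Step 2. A nonzero Bessel coefficient

For $v\in T$, consider the twisted Jacquet module $(\Sigma_v)_{U_2,x_3}$. The open orbit of $w_1$ gives a submodule compactly induced from the $\sigma^0_v\otimes\varepsilon_v$-isotypic part of the Bessel Jacquet module. Let $\Sigma_v^\circ$ consist of the vectors all of whose $P_2(F_v)$-translates map into this submodule. It is a $P_2(F_v)$-module. The compact induction of that Bessel datum to $P_2(F_v)$ is a subquotient of it.

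Let $D_0$ be the unipotent group with Lie algebra
$$x_1\wedge\langle x_2,x_3,y_3,e_d,w_d\rangle\ \oplus\ x_2\wedge\langle x_3,y_3,w_d\rangle\ \oplus\ F\,x_3\wedge w_d.$$
Give the three summands the character vectors $e_d$, $x_3$ and $w_d$. Put
$$X=\exp(Fx_1\wedge y_2),\quad Y=\exp(Fx_2\wedge e_d),\quad D=D_0X,\quad D'=D_0Y,$$
and extend the character trivially to $X$ and $Y$.

The $D$-coefficient $W_D$ is the Whittaker coefficient on $\mathrm{SO}_5$ of the $B_5(e_d)$-coefficient. The commutator pairs $X$ and $Y$ perfectly. Root exchange [GRS3, §7.1] gives
$$W_D(\varphi)=\int_{X(\mathbb A)}W_{D'}(x\varphi)\,dx.\tag{6}$$
The corresponding local integral is an isomorphism between the two twisted Jacquet modules.

Take $d=1$. Then $\Sigma_v^\circ$ has nonzero $D'$-Jacquet module. Indeed, the characters of $D'$ and of the unipotent part of $B_3(w_1)$ agree on their intersection. The reductive part meets $D'$ in $\exp(Fx_1\wedge e_1)$, where the character is nontrivial. So the orbit of the identity coset in the compact induction contributes the Whittaker model of $\sigma_v^0$.

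Choose $u\in\Sigma_T^\circ=\bigotimes_{v\in T}\Sigma_v^\circ$ with nonzero $D'$-class. Choose $u'\in\Sigma_T$ whose $D$-class corresponds to it.

Let $J=(\Sigma_T)_{U_1,e_1}$. We map $J$ to cusp forms on $\mathrm{SO}_5$, using all choices of the following data:

- an element $d\in F^\times$ that is a square at $T\cup\{v_1\}$;
- an element $m\in(P_1\cap P_2)(F_T)$ that carries the data for $1$ to the data for $d$, namely an element of the centre of $\mathrm O_5(F_T)$ followed by $x_i\mapsto tx_i$, $y_i\mapsto t^{-1}y_i$, with $t^{-2}=d$;
- a vector $\varphi^T\in\Sigma^T$ whose $v_1$-component lies in the $P_1$-submodule compactly induced from the $\rho_1$-isotypic part of $(\Sigma_{v_1})_{U_1,e_1}$.

The map sends $j$ to the $B_5(e_d)$-coefficient of $mj\otimes\varphi^T$. The condition at $v_1$ makes this coefficient cuspidal.

*These maps are jointly injective.* Their common kernel induces a $P_1(F_T)$-submodule of $\Sigma_T$. Tensor it with the allowed vectors $\varphi^T$. All $U_1$-Fourier coefficients of the resulting forms vanish on
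$$P_1(F_{T\cup\{v_1\}})\,\mathrm O(V)(\mathbb A^{T\cup\{v_1\}}).$$
This set has dense image in the automorphic quotient, by weak approximation for $\mathrm{SO}(V)$. So the forms vanish, and the kernel is zero.

Thus $J$ embeds in a product of components $\rho_T$ of cuspidal representations $\rho$ of $\mathrm{SO}_5$. The Whittaker functor is exact. It also commutes with products within a Bernstein component, because that component of the Gelfand–Graev representation is finitely generated over a Noetherian Hecke algebra [BH]. Hence $u'$ has nonzero Whittaker image in one of these $\rho_T$.

This $\rho$ has a generic Arthur parameter, since $\rho_{v_1}=\rho_1$. It is generic at $T\cup\{v_1\}$, and at the complex places, where the packets are singletons. At every other place it has a Bessel pairing with an unramified representation of split $\mathrm{SO}_8$. The Gross–Prasad character on its component group is then trivial, so it is generic there too [MW3].

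By descent [GRS3] and multiplicity one [A], $\rho$ is globally generic. Globally generic cuspidal representations of $\mathrm{SO}_5$ are determined by their components outside $S$. So the Whittaker coefficients of different $\rho$ cannot cancel on all translates outside $T$.

We conclude that $W_D(mu'\otimes\varphi^T)\ne0$ for some choice of data. By (6), $W_{D'}$ is nonzero on $\Sigma_T^\circ\otimes\Sigma^T$.

Expand this coefficient along $U_2$. Only the nonzero isotropic vectors $x_3+tx_1$ occur. After conjugating by $P_2(F)$, the $(U_2,x_3)$-coefficient is nonzero on $\Sigma_T^\circ\otimes\Sigma^T$. Expand it along $x_3\wedge V'$. By the definition of $\Sigma_T^\circ$, only $B_3$-coefficients occur, and they are cuspidal with the prescribed components at $T$. This proves the theorem apart from the archimedean conditions.

### Step 3. The archimedean conditions

Let $Q$ stabilize the flag $Fx_2\subset\langle x_1,x_2,x_3\rangle$, and let $U_Q$ be its unipotent radical. We may take $w\in\langle x_4,y_4\rangle$ in the coefficient just found. So the $(U_2,x_3)$-coefficient has nonzero constant term along $x_1\wedge x_3$.

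Expand this constant term along $\langle x_3,x_1\rangle\wedge\langle x_4,y_4\rangle$, with character vectors $(w,w')$. A nonzero term has $w$ anisotropic and, by cuspidality, $w'\notin Fw$. This gives a character $\chi$ of $U_Q$ in the open orbit, of subregular type $(5,3)$. Its coefficient $W_\chi$ is nonzero on $\Sigma_\infty\otimes u_T\otimes\Sigma^S$ for some $u_T\in\Sigma_T^\circ$.

Working with smooth vectors, put
$$\mathcal K=\{u\in\Sigma_\infty:W_\chi(u\otimes u_T\otimes\Sigma^S)=0\}.$$
Let $\mathcal Y\ne0$ be its annihilator in the continuous dual.

For $v\mid\infty$, let $\mathfrak g=\mathfrak{so}_8(\mathbb C)$ be the holomorphic factor of the complexified Lie algebra. Let $\mathcal W_v$ be the finite $W$-algebra of $(\mathfrak u_Q,\chi)$, reduced at the central character of $\Sigma_v^\vee$. Its associated graded ring is the coordinate ring of the Kleinian singularity $D_4$ [P]. That ring is generated by two elements $a,b$ of lowest degree and their Poisson bracket. Its only proper nonempty Poisson subvariety is the origin. So every nonzero two-sided ideal of $\mathcal W_v$ has finite codimension.

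*Generators.* The polynomial
$$\delta(\xi)=\langle x_2\wedge\xi^{\wedge3},\,x_2\wedge\xi^{\wedge3}\rangle$$
is an invariant of the Lie algebra fixing $x_2$. Its symmetrization $\Delta_{1,v}$ is central in the enveloping algebra of that Lie algebra, which contains $\mathfrak u_Q$. So it defines an element of $\mathcal W_v$.

On the Slodowy slice, $\delta$ has the Kazhdan degree of the quadratic Casimir, which is the lowest degree. On the intersection of the slice with $\mathfrak{so}_5\oplus\mathfrak{so}_3$, the form $x_2\wedge\xi_5^{\wedge2}$ is a nonzero constant. So there $\delta$ is a nonzero multiple of the Casimir of $\mathfrak{so}_3$, and is not a multiple of the Casimir of $\mathfrak g$.

Its symbol is therefore a nonzero element of the plane $\langle a,b\rangle$. The outer automorphism group $S_3$ acts irreducibly on this plane. Hence the three triality conjugates $\Delta_{1,v},\Delta_{2,v},\Delta_{3,v}$ generate $\mathcal W_v$.

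*Stability of $\mathcal K$.* We claim that each $\Delta_{i,v}$ preserves $\mathcal K$. Pull back to $\mathrm{Spin}(V)$. The following argument applies to any cusp form, so by triality it suffices to treat $i=1$.

Restrict the $(U_2,x_3)$-coefficient to the stabilizer $R=\mathbb G_a^4\rtimes\mathrm{Spin}_4$. It is bounded, with all its derivatives. The functional $W_\chi$ depends only on its projection $\phi$ to
$$\mathcal H=\operatorname{Ind}_{\mathbb A^4\,\mathrm{SL}_2(\mathbb A)}^{R(\mathbb A)}\Big(\psi_w\otimes L^2\big(\mathrm{SL}_2(F)\backslash\mathrm{SL}_2(\mathbb A)\big)\Big).$$
The operator $\Delta_{1,v}$ acts on $\mathcal H$ through a central differential operator of $\mathrm{SL}_2(F_v)$.

In the automorphic spectrum of $\mathrm{SL}_2$, the components outside $S$ determine the infinitesimal character at $v$. For cusp forms this follows from the adjoint lift and strong multiplicity one. For Eisenstein series it follows from the same statement for Hecke characters. By Mackey theory, the spectral projections of $\Delta_{1,v}$ thus belong to the von Neumann algebra generated by $R(\mathbb A^S)$.

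So $\Delta_{1,v}\phi$ is a limit of linear combinations of $R(\mathbb A^S)$-translates of $\phi$, at fixed level and in any given Sobolev norm. The functional $W_\chi$ is an integral over a compact set, so it is continuous for such a norm. This proves the claim. Hence $\mathcal Y$ is a module over every $\mathcal W_v$.

*Conclusion.* Choose nonzero polynomials $p_v$ that vanish at the eigenvalues of $\Delta_{1,v}$ on Bessel models for the members of $\mathcal E_v$. Suppose $\prod_vp_v(\Delta_{1,v})$ kills $\mathcal Y$. Taking a minimal subproduct that does so, we find a place $v$ and a nonzero $\mathcal W_v$-submodule killed by $p_v(\Delta_{1,v})$.

The annihilator of this submodule has finite codimension, so it contains a finite-dimensional simple module. By Skryabin's equivalence and Premet's theorem [P], the $\mathfrak g$-module it generates is killed by a two-sided ideal $I$ with subregular associated variety.

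The space $I\Sigma_\infty$ is invariant and is killed by a nonzero continuous functional. So it is zero. But $\Sigma_v$ is an irreducible principal series, and its annihilator has the whole nilpotent cone as associated variety. This is a contradiction.

Therefore $W_\chi\big(\prod_vp_v(\Delta_{1,v})\varphi\big)\ne0$ for some $\varphi\in\Sigma_T^\circ\otimes\Sigma^T$. Some cuspidal $\sigma$ in its Bessel expansion then has $\sigma_v\notin\mathcal E_v$ for every $v\mid\infty$. This proves Theorem 5.1. ∎

## 6. A double pole on $E_8$

**Proposition 6.1.** *There is no counterexample with $\Pi$ cuspidal.*

*Proof.* Suppose there is one, and take $\Xi$ from Proposition 4.1.

At a complex place the infinitesimal character of $\Pi_v$ contains $0$, by (T1). So the parameter contains a character $\bar z^{\,b}$ with $b\in\mathbb Z$. The bound for generic unitary representations forces $b=0$. Thus Theorem 5.1 applies.

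Choose $T$ so that outside it $\Pi$ and $\Xi$ are unramified with the stated parameters. For $v\mid\infty$, let $\mathcal E_v$ consist of the generic unitary $\sigma_v$ for which $L(s,\sigma_v)$ has a pole at $-\frac12$ or $L(s,\Pi_v\times\sigma_v)$ has a pole at $\frac12$. This set is finite. Take $\sigma$ from Theorem 5.1.

Let $S'$ consist of $T$, the archimedean places and the ramified places of $\sigma$. Let $k$ be the number of places where $\sigma_v$ is the untwisted Steinberg representation $\mathrm{St}$. None of these lies in $T$. Comparing with the complete $L$-functions gives
$$L^{S'}(\tfrac12,\Pi\times\sigma)\neq0,\qquad L^{S'}(\tfrac12,\sigma)=0,\qquad\operatorname{ord}_{s=-1/2}L^{S'}(s,\sigma)=k.\tag{7}$$

Let $P=MN\subset E_8$ be the maximal parabolic omitting $\alpha_7$, in Bourbaki's numbering. Then $M/Z_M=E_6^{ad}\times\mathrm{PGL}_2$. The dual nilradical has graded pieces $27\otimes2$, $27^\vee$ and $2$.

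Let $M(s)$ be the global intertwining operator for $\Xi\otimes\sigma$. It is the product of the local operators $M_v(s)$, $v\in S'$, and the scalar
$$\frac{L(s,\mathcal R\times\sigma)}{L(s+1,\mathcal R\times\sigma)}\cdot\frac{L(2s,\mathcal R)}{L(2s+1,\mathcal R)}\cdot\frac{L(3s,\sigma)}{L(3s+1,\sigma)},\tag{8}$$
where all $L$-functions omit $S'$. By (4), the first quotient is
$$\frac{L(s-1,\Pi\times\sigma)}{L(s+2,\Pi\times\sigma)}\cdot\frac{L(s-2,\sigma)L(s,\sigma)L(s+2,\sigma)}{L(s-1,\sigma)L(s+1,\sigma)L(s+3,\sigma)}.$$
By (7), its order at $s=\frac32$ is at most $k-1$. The second quotient has a simple pole there, from $\zeta(2s-2)$. The third is finite and nonzero. So (8) has order at most $k-2$.

Each $M_v(s)$ has order at most zero, as one sees on sections supported in the open cell. We claim that it has a pole at $\frac32$ when $\sigma_v=\mathrm{St}$.

At such a place $\Xi_v$ is spherical. Its Langlands datum, together with $\mathrm{St}$, defines a tempered representation of the Levi of a standard parabolic $R\subset P$, with a real exponent. By (4), at $s=\frac32$ this exponent is positive on every relative root of $R$ except $\alpha_7$, where it equals $-\frac12$. Let $R'$ be the adjacent parabolic across $\alpha_7$, and factor
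$$J_{\bar R|R}=J_{\bar R|R'}\,J_{R'|R}.$$
The operator $J_{\bar R|R'}$ converges at $s=\frac32$ and is nonzero.

The root $\alpha_6$ has level one, so it is not in the Levi of $R$. Hence $J_{R'|R}$ is induced from the $\mathrm{GL}_3$ operator for $\mathrm{St}|\cdot|^z\times1$, where $z=s-2$. Its product with the reverse operator is a nonzero multiple of
$$\frac{L(z,\mathrm{St})\,L(-z,\mathrm{St})}{L(1+z,\mathrm{St})\,L(1-z,\mathrm{St})}.$$
This has a simple pole at $z=-\frac12$. There the two segments are unlinked, so the convergent reverse operator is an isomorphism. Thus $J_{R'|R}$ has a pole with invertible residue, and $J_{\bar R|R}$ has a pole.

But $J_{\bar R|R}$ is also the Langlands quotient map for $\Xi_v$ followed by $M_v(s)$. This proves the claim.

So $M(s)$ has order at most $(k-2)-k=-2$ at $s=\frac32$. For cuspidal data on a maximal parabolic, all poles in $\operatorname{Re}s>0$ are simple [MW1, IV.3.11]. This is a contradiction. ∎

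## 7. The remaining case

**Proposition 7.1.** *There is no counterexample.*

*Proof.* By Lemma 3.2 and Proposition 6.1, we may assume $\Pi=\mathrm{Ad}(\tau)$ with $\tau=\mathrm{Ad}(\sigma)$. After a solvable base change, every finite component of $\sigma$ is a twist of an unramified or Steinberg representation.

Each local $\mathrm{SO}_8$-packet of $\Pi$ is now a single $H(F_v)$-orbit. An irreducible $\Sigma\subset L^2_c(H)$ has no self-twist, so its pull-back contains the whole global packet [HS, Chapter 4]. The argument in Lemma 3.2 gives $L^2_c(H)=\Sigma$. Thus the left side of (2) is the twisted character of $\Sigma$.

Among the character twists of an irreducible representation of $H(F_v)$, at most one is $\theta$-stable. Indeed, the characters form a finite 2-group on which $1-\theta$ is bijective. So $\Pi_v$ determines $\Sigma_v$.

Choose $f$ as in Proposition 2.2 so that the first term on the right of (2) is positive. Require $f_v^{\mathrm{SL}_3}$ to have trace zero on all discrete packets.

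*Suppose $\sigma$ has no Steinberg place.* The principal series of $H(F_v)$ with parameter $\mathrm{Ad}(\tau_v)$ is irreducible. This holds because $H$ is adjoint and the Kim–Shahidi bound $\frac19$ for $\sigma$ bounds all root exponents by $\frac23$. So this principal series is $\Sigma_v$. Descent to the torus gives
$$I_c^{\tilde H}(f)=\zeta\operatorname{tr}\tau(f^{\mathrm{SL}_3}),\qquad|\zeta|=1.$$
But (2) gives $I_c^{\tilde H}(f)>\operatorname{tr}\tau(f^{\mathrm{SL}_3})\ge0$, a contradiction.

*Suppose $\sigma_v$ is a twist of Steinberg.* Then $\Pi_v$ has parameter $S_3\oplus S_5$, where $S_n$ is the $n$-dimensional representation of the Deligne $\mathrm{SL}_2$. It suffices to show that the twisted character of $\Sigma_v$ is proportional to $f_v\mapsto\operatorname{tr}\mathrm{St}(f_v^{\mathrm{SL}_3})$. For then $I_c^{\tilde H}(f)=0$, contradicting (2).

Choose a unitary cuspidal $\tau'$ on $\mathrm{GL}_3$ that is Steinberg at $v$ and supercuspidal at some $u\nmid2$. Write its adjoint family as $1\oplus r(c')$. By (WR), any isobaric representation with this family has unitary constituents. It cannot contain $1$, since $L^S(s,\tau',\mathrm{Ad})$ is regular at $1$. So $r(c')$ is not isobaric.

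If two cuspidal representations of $\mathrm{GL}_3$ have the same adjoint family, their adjoint $\gamma$-factors agree at every finite place. This follows from the functional equation, after twisting by characters highly ramified at the other bad places. These factors detect supercuspidal representations and twists of Steinberg.

An adjoint lift from $\mathrm{GL}_2$ is never supercuspidal at $u$. So Lemma 3.2 and Proposition 6.1 show that $L^2_{c'}(G)=0$. Also, every term in the sum (2) for $c'$ is Steinberg at $v$. By the positivity used in Proposition 2.2,
$$I_{c'}^{\tilde H}(f)=\operatorname{tr}\mathrm{St}(f_v^{\mathrm{SL}_3})\cdot\lambda(f^v),\qquad\lambda\ne0.$$

The same comparison of $\gamma$-factors shows that the transfer of $c'$ to $\mathrm{GL}_8$ has parameter $S_3\oplus S_5$ at $v$. So every $\theta$-stable representation on the left has $v$-component $\Sigma_v$. This proves the proportionality. ∎

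## 8. Proofs of the main results

*Proof of Theorem A.* Uniqueness is strong multiplicity one. For totally complex $F$, Proposition 7.1 gives $\Pi=1\boxplus\Pi_7$. Proposition 2.2 and (T1) give the Arthur type and the stated local compatibility.

For general $F$, let $K$ run over its totally complex quadratic extensions. By Proposition 2.1, the conclusion holds for each $c_K$. The resulting representations agree over composita. Ramakrishnan's descent criterion [K, Appendix 1] gives an isobaric $\Pi_7$ over $F$ with base change $r(c_K)$ for all but finitely many $K$.

Choosing $K$ split at a given unramified place proves assertion 1. Base change preserves infinitesimal characters, which proves assertion 2. Choosing $K$ so that the constituents stay cuspidal and distinct ones stay distinct shows that $1\boxplus\Pi_7$ is of Arthur type. ∎

*Proof of Corollary B.* The infinitesimal character of $\Pi_7$ is regular and integral. Let $\mu|\cdot|^t$ be a constituent, with $\mu$ unitary. By Clozel's purity lemma, $\mu_\infty$ is tempered and its infinitesimal character is symmetric about zero.

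By self-duality and Arthur type, $\mu^\vee|\cdot|^t$ also occurs in $1\boxplus\Pi_7$. Regularity then forces $\mu=\mu^\vee$. So $\mu|\cdot|^t$ has associated Galois representations, and $\mu$ is tempered at its unramified places [BLGGT, Theorem 2.1.1]. Take the direct sum of these Galois representations. An unramified $\pi_v$ is tempered exactly when every $t$ is zero, and this condition does not depend on $v$. ∎

*Proof of Corollary C.* Here $\Pi_7$ has level one and infinitesimal character
$$\{0,\ \pm(\ell-1),\ \pm\ell,\ \pm(2\ell-1)\}.$$

There is no nontrivial level one algebraic cuspidal representation of $\mathrm{PGL}_n$ of motivic weight below 11 [CL]. For $\ell=2$ this forces $\Pi_7=1[7]$. Then every $\pi_p$ is trivial, which is impossible. So $\ell\ge3$.

The only consecutive weights are then $\ell-1,\ell$ and their negatives. Hence either all constituents are unitary, or $\Pi_7=\mu[2]\boxplus\Pi_3$ with $\mu$ holomorphic of weight $2\ell$. In the second case, (3) and the temperedness of $\mu$ and $\Pi_3$ give $\Pi_3=\mathrm{Sym}^2\mu$. With the proof of Corollary B, this proves assertion 2.

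In either case, the archimedean parameter has three two-dimensional summands, which give the three factors $\Gamma_{\mathbb C}$. The product of their determinants is the sign character. The central character is trivial, so the remaining summand is the sign character, which gives $\Gamma_{\mathbb R}(s+1)$.

Thus $\Lambda(s,\pi)$ is the complete $L$-function of $\Pi_7$, and its root number is $i^{8\ell}=1$. A constituent of degree one would be the trivial character, whose archimedean component does not occur. So $\Lambda(s,\pi)$ is entire. ∎
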